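\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\title{Exact asymptotics of the longitudinal correlation function\\
of the $XXZ$ spin chain in a magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ft}{\mathfrak t}
\newcommand{\sA}{\mathsf A}
\newcommand{\sD}{\mathsf D}
\newcommand{\sT}{\mathsf T}
\newcommand{\sn}{\mathsf n}
\newcommand{\ep}{\varepsilon_{\mathrm p}}
\newcommand{\eh}{\varepsilon_{\mathrm h}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
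\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\maketitle

\begin{abstract}
The large-distance behaviour of the ground-state correlation function
$\langle\sigma_1^z\sigma_{m+1}^z\rangle$ of the $XXZ$ chain is determined for
every anisotropy $-1<\Delta<1$ and every field strictly between zero and
saturation. We prove that its connected part is the sum of a term in $m^{-2}$,
an oscillating term in $m^{-2\cZ^2}$ and a remainder smaller by almost a full
power of $m$, where $\cZ$ is the dressed charge at the Fermi point. The proof
assumes neither the string hypothesis nor the convergence of a form factor
series.
\end{abstract}

\section{Introduction}

Our subject is the longitudinal two-point function in the ground state of
\begin{equation}
H=\sum_n\bigl(\sigma_n^x\sigma_{n+1}^x+\sigma_n^y\sigma_{n+1}^y
+\Delta\sigma_n^z\sigma_{n+1}^z-h\sigma_n^z\bigr),
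\end{equation}
with $\Delta=\cos\zeta$, $0<\zeta<\pi$ and $0<h<h_c=2(1+\Delta)$. Put
\[
p'(u)=\frac{2\sin\zeta}{\cosh2u-\cos\zeta},\qquad
K(u)=\frac{\sin2\zeta}{\pi(\cosh2u-\cos2\zeta)} .
\]
The root density $\rho$, the dressed charge $Z$ and the dressed energy
$\varepsilon$ solve
\begin{equation}\label{lin}
f(u)+\int_{-q}^qK(u-w)f(w)\,dw=f_0(u)
\end{equation}
with $f_0=p'/2\pi$, $f_0=1$ and $f_0=2h-2p'\sin\zeta$ respectively. The
condition $\varepsilon(q)=0$ fixes $q\in(0,\infty)$ \cite{DGK}. We write
$\cZ=Z(q)$ and $D=\int_{-q}^q\rho\in(0,\frac12)$. On a ring of even length $L$
the ground state has $N\sim DL$ down spins \cite{YY,Koz}, and
$\langle\cdot\rangle$ denotes its limit as $L\to\infty$.

The exponents of this model were predicted by Luther and Peschel \cite{LP} and,
in a field, by Haldane \cite{Hal}. Fujii and Wadati \cite{FW} argued from an
operator-valued Riemann--Hilbert problem that the two-point function behaves as
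a power of the distance. They assumed that this problem is solvable and
obtained no exponent. Kitanine, Kozlowski, Maillet, Slavnov and Terras derived
both leading terms, with their amplitudes, from the Bethe ansatz
\cite{K1,K2,K3}. Their derivations, like the later one in \cite{Koz2}, rest on
unproved assumptions about the convergence of a series or about the states that
dominate it.

Unconditional results are more limited. Benfatto and Mastropietro \cite{BM}
obtained the asymptotics for small $|\Delta|$ by renormalization. At $h=0$,
convergence of the associated six-vertex height function to the Gaussian free
field was shown for $\frac12\le\Delta\le1$ in \cite{DKLM} and for
$-1<\Delta\le1$ in the preprint \cite{OAI}. Also at $h=0$, Ryan \cite{Ry} proved
polynomial decay of spin correlations for $-\frac12\le\Delta\le1$. For $h\ne0$
we know of no earlier proof of power-law decay outside the perturbative range.
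We prove the predicted formula for all $\Delta$ and $h$ as above.

\begin{theorem}
Let $-1<\Delta<1$, $0<h<h_c$ and $\theta=\min(2,2\cZ^2)$. There is a constant
$\cA\ge0$ such that, for every $\delta>0$, as $m\to\infty$,
\begin{equation}\label{main}
\langle\sigma_1^z\sigma_{m+1}^z\rangle=(1-2D)^2-\frac{2\cZ^2}{\pi^2m^2}
+\cA\,\frac{\cos2\pi Dm}{m^{2\cZ^2}}+O(m^{-\theta-1+\delta}).
\end{equation}
If $\Delta>0$, then $\cZ<1$ and $\cA>0$. If $\Delta<0$, then $\cZ>1$.
\end{theorem}

So $\theta$ is the exact decay exponent (at $\Delta=0$ one has the classical
values $\cZ=1$, $\cA=2/\pi^2$). When the oscillating term exceeds the remainder,
$\cA$ is the limit of the form factor (\ref{AL}), which was evaluated in
\cite{K2}.

In section~\ref{sec2} we show that the infinite chain may be replaced by a ring
whose length is a fixed power of $m$. Section~\ref{sec3} contains the main step.
It shows that on such a ring the low-energy part of the spin operator is
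exhausted, up to negligible weight, by particle--hole states with real Bethe
roots. In section~\ref{sec4} we estimate their form factors uniformly and sum
them by the scheme of \cite{K3}. Section~\ref{sec5} comments on the scope of the
result.

\section{Determinant representation}\label{sec2}

Throughout, $u=x+iy$ is taken modulo $i\pi$. We put $u_0=i\zeta/2$,
$f^\pm(u)=f(u\pm i\zeta)$ and $I=[-q,q]$, and $I_b$ is the complex
$b$-neighbourhood of $I$. Positive constants $C,c$ do not depend on $L$, $m$ or
the eigenstate considered, and $L$ is large.

\subsection{Ground state}

The first lemma collects known facts \cite{YY,DGK,Koz}.

\begin{lemma}\label{real}
One has $\rho>0$ on $\mathbb R$ and $\varepsilon'>0$ on $(0,\infty)$. If
$\Delta<0$ then $Z>1$ on $I$. If $\Delta>0$ then $\frac12<Z<1$ on $I$, and
$\Re\rho>0$ for $|y|<\zeta/2$.
\end{lemma}

\begin{proof}
We have $\|K\|_{L^1}=|1-2\zeta/\pi|<1$. For $\Delta\le0$ the kernel $-K$ is
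non-negative, even and non-increasing on $\mathbb R_+$. The claims follow from
the Neumann series, applied for $\varepsilon'$ on odd functions.

For $\Delta>0$ rewrite (\ref{lin}) as
$f=f_\infty+\int_{\mathbb R\setminus I}R_\infty(\cdot-w)f(w)dw$, where
\[
\rho_\infty=\frac1{2\zeta\cosh(\pi u/\zeta)},\quad
Z_\infty=\frac{\pi}{2(\pi-\zeta)},\quad
\varepsilon_\infty=2hZ_\infty-4\pi\rho_\infty\sin\zeta .
\]
The kernel $R_\infty$ has mass less than $1$. It is the convolution of
$\rho_\infty$ with a positive even function decreasing on $\mathbb R_+$
\cite{YY,Koz}. The same series gives $\varepsilon'>0$ and $Z>Z_\infty$, hence
$Z<1$. It also shows that $\rho$ is the convolution of $\rho_\infty$ with a
positive measure, and $\Re\rho_\infty>0$ for $|y|<\zeta/2$.
\end{proof}

On $\mathbb R$ put $\ep=\max(\varepsilon,0)<2h$ and $\eh=\max(-\varepsilon,0)$,
and let $v_F=\varepsilon'(q)/2\pi\rho(q)$. We need the dressed energy at complex
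points, which was studied for $\Delta>0$ in \cite{FGK}. The function
$\cP(u)=\pi^{-1}\Re(i\coth u)$ is the Poisson kernel of the strip $0<y<\pi/2$.
Define
\[
U(u)=\int_I\cP(u-w)\eh(w)\,dw,\qquad
X(u)=\tfrac12\bigl(U(u)+U^-(u)\bigr)-2\pi\sin\zeta\;\cP(u-u_0).
\]
On the lines $y=0$ and $y=\zeta$, a function that jumps is assigned the mean of
its one-sided limits.

\begin{lemma}\label{X}
One has $X(\bar u+i\zeta)=-X(u)$, $\Re\varepsilon=2h+X^+-X$ and
\begin{equation}\label{bv}
X(x-i0)=h-\tfrac12\ep(x),\qquad X(x+i0)=h-\tfrac12\ep(x)+\eh(x).
\end{equation}
Moreover $X\le h$ outside the strip $0\le y\le\zeta/2$. For each $b>0$ there is
$c>0$ such that $X\le h-c$ on $\{-\pi/2\le y<0\}\setminus I_b$.
\end{lemma}

\begin{proof}
The first identity holds because $\cP(\bar u)=-\cP(u)$. The second follows from
(\ref{lin}), $\Re K=\frac12(\cP^+-\cP^-)$ and
$\Re p'(u)=\pi(\cP(u+u_0)-\cP(u-u_0))$. Together they give
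$X(x+i0)+X(x-i0)=2h-\varepsilon(x)$. The jump of $X$ across $\mathbb R$ is
$\eh$, so (\ref{bv}) follows.

By the first identity $X$ vanishes on the lines $y=\zeta/2$ and
$y=(\zeta-\pi)/2$. It is harmonic and bounded below in the two strips between
these lines and $\mathbb R$, and it tends to $0$ as $|x|\to\infty$. The maximum
principle gives $X\ge0$ in both strips and $X\le h(1-2|y|/(\pi-\zeta))$ in the
lower one. By reflection $X\le0$ on the other half of the cylinder. The last
claim follows from these bounds and (\ref{bv}).
\end{proof}

We use the algebraic Bethe ansatz in the conventions of \cite{K2}. The monodromy
matrix has entries $\sA,\mathsf B,\mathsf C,\sD$ and vacuum eigenvalues
$a(u)=\sinh^L(u-u_0)$, $d(u)=\sinh^L(u+u_0)$. Put $\sT=\sA+\sD$ and
$\sn_j=(1-\sigma_j^z)/2$. Then $\sA(\bar u)^\dagger=\sD(u)$, the operator
$\sT(u_0)/d(u_0)$ is a unit translation, and $\sA(u_0)=\sT(u_0)\sn_1$. In the
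sector with $N$ down spins, a joint eigenvalue $\Lambda(u)$ of the normal
operators $\sT(u)$ has energy
\begin{equation}\label{trace}
E=2hN+2i\sin\zeta\;\partial_u\log(\Lambda/d)(u_0),
\end{equation}
up to a constant which we drop.

Let $p$ and $\vartheta$ be the odd primitives of $p'$ and $2\pi K$. For
$\mu=\{\mu_1,\dots,\mu_N\}$ put $|\mu\rangle=\prod\mathsf B(\mu_k)|0\rangle$,
$\langle\mu|=\langle0|\prod\mathsf C(\mu_k)$, $Q(u)=\prod\sinh(u-\mu_k)$ and
\[
\fa=\frac{aQ^+}{dQ^-}=-e^{2\pi i\xi},\qquad
\xi(u)=\frac{Lp(u)}{2\pi}-\frac1{2\pi}\sum_k\vartheta(u-\mu_k)+\frac{N+1}2 .
\]
The Bethe equations for $\sA+\kappa\sD$ are $\fa(\mu_k)=-\kappa$. The lowest
state $\Omega$ of the sector, normalized to one, has real roots $\lambda_j$ with
$\xi_0(\lambda_j)=j$ \cite{YY}. The subscript $0$ always refers to these roots.
We write $\Lambda_d=dQ_0^-/Q_0$, so that $\Lambda_0=\Lambda_d(1+\fa_0)$.

Let $\ft(u,w)=\coth(u-w)-\coth(u-w-i\zeta)$ and
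$\mathcal V(\mu)=\prod_{j<k}\sinh(\mu_k-\mu_j)$. Slavnov's formula
\cite{Sl,K2} states that, for arbitrary $\mu$,
\begin{equation}\label{slav}
\langle\lambda|\mu\rangle=\pm
\frac{\prod_kd(\lambda_k)d(\mu_k)Q_0^-(\mu_k)}{\mathcal V(\lambda)\mathcal V(\mu)}
\det\bigl[\ft(\mu_k,\lambda_j)-\fa_0(\mu_k)\ft(\lambda_j,\mu_k)\bigr],
\end{equation}
with a sign depending only on $N$. For a solution of the Bethe equations,
Gaudin's formula is
\begin{equation}\label{gaud}
\langle\mu|\mu\rangle=(-2\pi i)^N\det\Theta_\mu\prod_k\frac{\xi'adQ^-}{Q'}(\mu_k),
\qquad
(\Theta_\mu)_{kl}=\delta_{kl}+\frac{K(\mu_k-\mu_l)}{\xi'(\mu_l)} .
\end{equation}

Kozlowski \cite{Koz} proved that $L^{-1}\sum f(\lambda_j)\to\int_If\rho$ for
bounded Lipschitz $f$ when $N/L\to D$. We need an analytic form of this fact.
Let $\mathcal H$ be the Banach space of bounded holomorphic functions on a thin
neighbourhood of $[-D/2,D/2]$. For $\Sigma\in\mathcal H^*$, acting on the
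variable $s'$, consider the equation
\begin{equation}\label{ift}
p(\lambda(s))-\Sigma\bigl[\vartheta(\lambda(s)-\lambda(s'))\bigr]=2\pi s,
\qquad\lambda\in\mathcal H .
\end{equation}
For $\Sigma_\infty=\int_{-D/2}^{D/2}$ it is solved by the inverse function of
$\int_0^u\rho$. The linearization at this solution sends $\dot\lambda$ to $2\pi$
times the left side of (\ref{lin}) with $f=\rho\dot\lambda$, so it is
invertible. Hence (\ref{ift}) has a locally unique solution $\lambda_\Sigma$,
holomorphic in $\Sigma$ near $\Sigma_\infty$.

For $\Sigma_{L,N}f=L^{-1}\sum_{j=1}^Nf\bigl((j-\frac{N+1}2)/L\bigr)$, the inverse
of $(\xi_0-\frac{N+1}2)/L$ solves (\ref{ift}). By Kozlowski's theorem it
coincides with $\lambda_\Sigma$ once $1/L$ and $|N/L-D|$ are small. Therefore,
in a strip around $\mathbb R$,
\begin{equation}\label{xi0}
\xi_0(u)/L=D/2+\int_0^u\rho+O\bigl(L^{-1}+|N/L-D|\bigr).
\end{equation}

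\subsection{Thermodynamic limit}

The next lemma records the structure of the multiple-sum formula of \cite{KMT}.
Let $g(w,u)$ solve
\[
g(w,u)+\sum_l\frac{K(w-\lambda_l)}{\xi_0'(\lambda_l)}\,g(\lambda_l,u)
=\frac i{2\pi}\bigl(\ft(u,w)-\fa_0(u)\ft(w,u)\bigr).
\]

\begin{lemma}\label{sums}
Let $\mathsf X_1,\dots,\mathsf X_n\in\{\sA,\sD\}$. Then
$(\Omega,\mathsf X_n(u_n)\cdots\mathsf X_1(u_1)\Omega)/\prod\Lambda_d(u_k)$ is a
sum of at most $(n+1)^n$ expressions
\[
\prod_{k\in J}\fa_0(u_k)\sum_{l_1,\dots,l_s}
\frac{\Pi}{\xi_0'(\lambda_{l_1})\cdots\xi_0'(\lambda_{l_s})}
\det_{i,j\le s}g(\lambda_{l_i},u_{k_j}),\qquad s\le n,\quad k_j\notin J .
\]
Here $\Pi$ is, up to sign, a product of $O(n^2)$ hyperbolic sines and their
reciprocals, of a form independent of $L$ and $N$. The arguments in its
denominator are of the types $u_k-u_{k'}$, $u_k-\lambda$, $u_k-\lambda-i\zeta$,
$\lambda-\lambda'\pm i\zeta$ and, for $k\in J$ only, $u_k-\lambda+i\zeta$.
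\end{lemma}

\begin{proof}
Apply $n$ times the action formula \cite{KBI}
\[
\sA(u)|V\rangle=\sum_{w\in V\cup\{u\}}a(w)
\frac{\prod_{w'\in V}\sinh(w-w'+i\zeta)}
{\prod_{w'\in V\cup\{u\}\setminus\{w\}}\sinh(w-w')}\,
\bigl|V\cup\{u\}\setminus\{w\}\bigr\rangle
\]
or its analogue for $\sD$, with $d$ and $-i\zeta$. Apart from factors belonging
to $\Pi$, removing $u_k$ gives $\Lambda_d(u_k)$ or $\Lambda_d(u_k)\fa_0(u_k)$.
Removing $\lambda_l$ gives $\pm(dQ_0^-/Q_0')(\lambda_l)$, by the Bethe equations.

In the final set, roots $\lambda_{l_i}$ have been replaced by variables
$u_{k_j}$. At $\mu=\lambda$ the matrix in (\ref{slav}) is
$-2\pi i(\xi_0'(\lambda_k)\delta_{jk}+K(\lambda_j-\lambda_k))$. By Cramer's rule
the ratio of the two determinants is
$\det[g(\lambda_{l_i},u_{k_j})/\xi_0'(\lambda_{l_i})]$. The prefactor in
(\ref{slav}) supplies $\Lambda_d(u_{k_j})$ and $(Q_0'/dQ_0^-)(\lambda_{l_i})$.
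It also supplies a Vandermonde product of the removed roots in the denominator,
which cancels the same product arising from the action. The determinant vanishes
when two indices $l_i$ coincide, so the sums are unrestricted.
\end{proof}

A direct estimate of this formula gives a finite-size error that grows faster
than exponentially in $m$. We reduce it to a power by interpolating in $1/L$ and
using that the expectation value lies in $[0,1]$. This idea is borrowed from the
polynomial method of \cite{CGTV}.

\begin{lemma}\label{rate}
For $N=\lfloor DL\rfloor$ and $L\ge Cm^6$,
\[
\bigl|(\Omega,\sn_1\sn_{m+1}\Omega)-\langle\sn_1\sn_{m+1}\rangle\bigr|
\le Cm^{12}/L+Ce^{-m^3}.
\]
\end{lemma}

\begin{proof}
The finite-ring expectation is that of $\sA\sT^{m-1}\sA/\Lambda_d^{m+1}$ at
$u_0$. Give the factors separate arguments $u_k$, and average over the circles
$|u_k-u_0|=c(1+k/m)$ with $c$ small. In Lemma~\ref{sums} the terms containing
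$\fa_0(u_k)$, directly or through $g$, total at most $e^{Cm^2\log(2m)-L}$.
Indeed $a$ has a zero of order $L$ at $u_0$, and the denominators
$\sinh(u_k-\lambda+i\zeta)$ cancel against $Q_0^+(u_k)$.

The other terms depend on $L$ and $N$ only through $\Sigma=\Sigma_{L,N}$, since
$\sum f(\lambda_l)/\xi_0'(\lambda_l)=\Sigma[\lambda_\Sigma'\,f\circ\lambda_\Sigma]$.
They define a holomorphic function $\Phi[\Sigma]$ on a fixed ball around
$\Sigma_\infty$, bounded by $e^{Cm^2\log(2m)}$.

Take $r\ge Cm^3$, so that $|\Phi|\le e^r$, and define
\[
\Sigma^r_{D',\tau}f=\int_{-D'/2}^{D'/2}f+i\tau\sum_\pm\pm\int_0^r
\frac{f(\pm\frac{D'}2+i\tau t)-f(\pm\frac{D'}2-i\tau t)}{e^{2\pi t}+1}\,dt .
\]
By the Abel--Plana formula,
$\|\Sigma^r_{N/L,1/L}-\Sigma_{L,N}\|\le Ce^{-2\pi r}$ for $L\ge Cr$. The function
$\Phi[\Sigma^r_{D',\tau}]$ is holomorphic and bounded by $e^r$ for $|D'-D|<2c$,
$|\tau|<2c/r$. Truncating its Taylor series gives a polynomial $\mathsf p$ of
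degree at most $Cr$ such that
\[
|\mathsf p(N/L,1/L)-(\Omega,\sn_1\sn_{m+1}\Omega)|\le e^{-r}
\qquad(|N/L-D|\le c,\ L\ge Cr).
\]

Let $M$ be the maximum of $|\mathsf p|$ on the real rectangle $|D'-D|\le c$,
$0\le\tau\le\tau_0$. Every point of the rectangle is within $C\tau_0$ in $D'$ and
$C\tau_0^2$ in $\tau$ of a point $(N/L,1/L)$ in it, where $|\mathsf p|\le2$.
Markov's inequality gives $|\partial_{D'}\mathsf p|\le Cr^2M$ and
$|\partial_\tau\mathsf p|\le Cr^2M/\tau_0$. Hence $M\le2+Cr^2\tau_0M$. With
$\tau_0=c'/r^2$ and $c'$ small we get $M\le4$ and $|\nabla\mathsf p|\le Cr^4$.
Arbitrarily large $r$ shows that the limit $N/L\to D$ exists, and $r=Cm^3$ gives
the bound.
\end{proof}

\section{Low-lying eigenstates}\label{sec3}

From now on we fix a small $\delta>0$ and take
\begin{equation}\label{window}
m^{24}\le L\le m^{96},\qquad N=\lfloor DL\rfloor,\qquad\epsilon=m^{-1+2\delta}.
\end{equation}
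We write $O^*(f)$ for $O(f\log^CL)$.

\subsection{Particle--hole states}

Tarasov and Varchenko \cite{TV} proved that for generic anisotropy, twist and
inhomogeneities the Bethe vectors form a basis of each sector. Let these
parameters tend to ours, and pass to convergent subsequences of the normalized
functions $Q$. It follows that for every joint eigenvalue $\Lambda$ the Baxter
equation
\begin{equation}\label{TQ}
\Lambda Q=aQ^++dQ^-
\end{equation}
has a non-zero solution such that $e^{Nu}Q$ is a polynomial of degree at most
$N$ in $e^{2u}$. Since $\Lambda$ is real on $\mathbb R$, we may take $Q$ real.
Its $N$ roots then form a self-conjugate set, in which we allow $x=\pm\infty$.

Suppose that a solution $Q$ has $N$ distinct real roots. For any other solution
$\tilde Q$, the function $Q^-\tilde Q-Q\tilde Q^-$ vanishes to order $L>2N$ at
$u_0$, hence identically. Thus $\tilde Q/Q$ is $i\zeta$-periodic with only real
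poles, and is constant. If the Bethe equations are also non-degenerate at these
roots, only one generic solution can converge to them, by the implicit function
theorem. The eigenvalue $\Lambda$ is then simple.

Put $E_*=-\frac L{2\pi}\int\eh p'$. For a solution with real roots,
(\ref{trace}) and (\ref{lin}) give
$E-E_*=\sum\varepsilon(\mu_k)+\int\eh\,d\xi$. We use the following estimate,
where $\{\cdot\}$ is the fractional part. If $\xi-\xi_0$ has variation $O^*(1)$
on $I$, then
\begin{equation}\label{saw}
\int\eh'(x)\bigl(\{\xi(x)\}-\tfrac12\bigr)dx=O^*(1/L).
\end{equation}
To see this, write $dx=(d\xi+d(\xi_0-\xi))/\xi_0'$ and integrate the first term
by parts.

Suppose now that the roots are real and lie in $I_b$, and that
$\xi-\xi_0=O^*(1)$ on $I_{2b}$, with $b$ small and fixed. A hole is a point of
$I$, other than a root, at which $\xi$ is an integer. By (\ref{saw}),
$E_0-E_*=O^*(1/L)$ and
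\begin{equation}\label{ph}
E-E_0=\sum_k\ep(\mu_k)+\sum_{\text{holes }x}\eh(x)+O^*(1/L).
\end{equation}

A \emph{particle--hole label} consists of an integer $\ell$ and a pair of
partitions $Y=(Y^R,Y^L)$, with $|\ell|\le\log^2L$ and
$|Y|=|Y^R|+|Y^L|\le\epsilon L/v_F$. Put $n_k=k+Y^R_{N+1-k}-Y^L_k$. For complex
$\alpha$ with $|\alpha-\ell|\le1$ consider the equations
$\xi(\mu_k)=n_k+\alpha$, which have twist $\kappa=e^{2\pi i\alpha}$. With
$\nu=\sum_k(\delta_{\mu_k}-\delta_{\lambda_k})$ they read
\begin{equation}\label{F}
\xi_0(\mu_k)=n_k+F(\mu_k),\qquad
F(u)=\alpha+\frac1{2\pi}\int\vartheta(u-w)\,d\nu(w).
\end{equation}

\begin{lemma}\label{states}
Equations (\ref{F}) have a unique solution near $I$ with
$|F(\mu_k)|\le\log^3L$. It is non-degenerate, holomorphic in $\alpha$ and real
for real $\alpha$, and $F=\alpha Z+O^*(\epsilon)$ on $I_{2b}$. At $\alpha=\ell$
distinct labels give distinct simple eigenvalues. Their momentum and energy
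relative to $\Omega$ are
\begin{equation}\label{Pw}
P=\frac{2\pi}L\bigl(N\ell+|Y^R|-|Y^L|\bigr),\qquad
\omega=\frac{2\pi v_F}L|Y|+O(\epsilon^2).
\end{equation}
\end{lemma}

\begin{proof}
Put $\mu_k=\xi_0^{-1}(n_k+f_k)$ and consider the map $(f_k)\mapsto(F(\mu_k))$ on
$\max|f_k|\le\log^3L$. Its Jacobian has entries
$-K(\mu_k-\mu_l)/\xi_0'(\mu_l)$, plus diagonal terms $O^*(1/L)$. The absolute row
sums are at most $\|K\|_{L^1}+o(1)<1$. For $f_k=\alpha Z(\lambda_k)$, Taylor
expansion, (\ref{xi0}) and (\ref{lin}) give $F=\alpha Z+O^*(\epsilon)$. So this
vector is a fixed point up to $O^*(\epsilon)$, and the contraction principle
proves the claims on the solution.

The roots determine the integers $n_k+\ell$, hence the label. Distinctness and
simplicity of the eigenvalues follow from the discussion of (\ref{TQ}). Summing
the equations gives $P=\int p\,d\nu$. Finally, evaluate the sums in (\ref{ph}) at
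fixed $\xi$. For the integers $k+\ell$ they are $O^*(1/L)$. One reaches
$n_k+\ell$ by $|Y|$ unit moves near $\pm q$, each of which adds
$(2\pi v_F/L)(1+O(\epsilon))$.
\end{proof}

\subsection{Completeness at low energy}

Fix a box $\cB=\{|x|\le x_1,\ 0\le y\le y_1\}$ with $x_1>q+1$ and $X<h$ for
$|x|\ge x_1-1$. If $y_1$ is slightly larger than $\zeta/2$, then
\begin{equation}\label{small}
|\fa_0(u)|\le e^{-cLy}
\end{equation}
on $\cB$ and on a slightly wider and taller box. For $\Delta\le0$ this holds
because $|Q_0^+/Q_0^-|\le1$ when $0\le y\le\pi/2$. For $\Delta>0$ it follows from
Lemma~\ref{real}, since $-L^{-1}\partial_y\log|\fa_0|\to2\pi\Re\rho$. We choose
$b$ small after $\cB$.

For an eigenvalue $\Lambda$ put $G=\Lambda/\Lambda_d$. This function is
holomorphic near $\cB$, and $|G(u_0)|=1$. Call $\Lambda$ \emph{tame} if
$|G|\le L^{C_0}$ on $\cB$.

\begin{lemma}\label{tame}
For a suitable constant $C_0$, the projection of $\sn_1\Omega$ on the
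eigenvalues that are not tame has squared norm at most $1/L$.
\end{lemma}

\begin{proof}
By conservation of spin at each vertex, $[\sT(u),\sn_1]$ is the difference of
$\sD(u)$ and a translate of it. Hence
$\|\sT(u)\sn_1\Omega\|\le|\Lambda_0(u)|+2\|\sD(u)\Omega\|$. Apply
Lemma~\ref{sums} to $\|\sD(u)\Omega\|^2=(\Omega,\sA(\bar u)\sD(u)\Omega)$. Note
that $|\Lambda_d|(1+|\fa_0|)$ takes equal values at $u$ and $\bar u$, and that
$\fa_0$ is bounded within $3/L$ of $\cB$. In this region the holomorphic vector
$W(u)=\sT(u)\sn_1\Omega/\Lambda_d(u)$ therefore satisfies
\[
\|W(u)\|\le C\dist(y,\{0,\pi-\zeta\})^{-C}.
\]
The subharmonic function $\log\|W\|$ is bounded by its mean over discs of radius
$1/L$. This gives $\|W\|\le L^C$ within $1/L$ of $\cB$.

In an orthonormal eigenbasis $\|W\|^2=\sum_n|\mathsf f_n|^2|G_n|^2$, where
$\mathsf f_n$ are the components of $\sn_1\Omega$. Now $\sup_\cB|G_n|^2$ is at
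most $L^2$ times the integral of $|G_n|^2$ over the $1/L$-neighbourhood of $\cB$.
So $\sum_n|\mathsf f_n|^2\sup_\cB|G_n|^2\le L^C$, and Chebyshev's inequality
applies.
\end{proof}

\begin{lemma}\label{complete}
Every tame eigenvalue with $E\le E_0+\epsilon$ is one of those in
Lemma~\ref{states}.
\end{lemma}

\begin{proof}
Let $Q$ be a real solution of (\ref{TQ}) and put $R=Q/Q_0$. This function is
holomorphic outside $I_b$, including at $x=\pm\infty$.

\emph{Step 1: few roots lie away from $I$.}
Let $M(t)$ be the supremum of $|R|$ outside $I_t$. Equation (\ref{TQ}) reads
$GR=R^-+\fa_0R^+$. By (\ref{small}), $|GR|\le2M(4b)$ on the upper half of
$I_{3b}\setminus I_b$.

The function $C_0\log L-\log|G|$ is non-negative and superharmonic in $\cB$. On a
smooth subdomain, its area integral is at most a constant times its value at
$u_0$. So $\log|G|$ has $L^1$ norm $O(\log L)$ on the upper half of $I_{3b}$. We
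average $\log|R|$ over discs of radius $b$ centred on $\partial I_{2b}$ and use
$|R(\bar u)|=|R(u)|$. This gives $M(2b)\le L^CM(4b)$.

Normalize $M(2b)=1$. Then $|R|\ge L^{-C}$ somewhere outside $I_{4b}$. Jensen's
formula and the Borel--Carath\'eodory inequality yield the following on each
fixed compact set outside $I_{3b}$. The function $R$ has $O(\log L)$ zeros. At
distance at least $s$ from all zeros, where $s<\frac12$,
\begin{equation}\label{jen}
|R|\ge s^{C\log L},\qquad|R'/R|\le Cs^{-1}\log L .
\end{equation}
The argument of $R$ has variation $O(\log L)$ on segments.

These bounds apply to $R^-$ near $\cB$. We also have
\begin{equation}\label{asmall}
|\fa R^-|\le e^{-cLy}\quad\text{on }\cB .
\end{equation}
For $\zeta\le\pi/2$ this follows from (\ref{small}) and $|R^+|\le1$. For
$\zeta>\pi/2$ it follows from $|Q^+/Q_0^-|\le1$. That bound is clear outside
$I_{2b}+i(\pi-\zeta)$, and it holds inside by the maximum principle.

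\emph{Step 2: every such root costs energy.}
Surround the $O(\log L)$ zeros of $Q^-$ near $\cB$ by discs of radius
$e^{-\log^2L}$. Choose $y_L\in[L^{-2/3},2L^{-2/3}]$ and
$r_0\in[L^{-C_1},2L^{-C_1}]$ so that the line $y=y_L$ and the circle
$|u-u_0|=r_0$ miss these discs. For $C_1$ large, tameness and $|G(u_0)|=1$ show
that $\Lambda$ has no zero on or inside the circle. By (\ref{jen}) and
(\ref{asmall}), $|\fa|\le\exp(-cL^{1/3})$ in the part $y\ge y_L$ of $\cB$ outside
the discs.

Let $X_*$ equal $0$ inside the circle and $X$ elsewhere, and put
$\Psi=\max(X_*-h,0)$. By Lemma~\ref{X}, $\Psi$ is supported in $\cB$ and
$\Psi(x+i0)=\eh(x)$. We derive three relations, taking imaginary parts in
$[-\pi/2,\pi/2)$.

(a) On the circle, $\oint\coth(u-u_0)\,d\log(1+\fa)=o(1)$. Since
$1+\fa=\Lambda Q/dQ^-$, taking residues turns (\ref{trace}) into
\[
E=\sum_k\bigl[2h-2\pi\sin\zeta\,
\bigl(\cP(\mu_k+u_0)-\cP(\mu_k-u_0)\bigr)\bigr]+o(1),
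\]
where $\cP$ is replaced by $0$ within $r_0$ of its pole. On $\mathbb R$ we have
$\xi'=Lp'/2\pi-\sum\Re K(\cdot-\mu_k)$, and $U+U^-=O(r_0)$ inside the circle.
Hence
\[
E-E_*=\sum_k\bigl[2h+X_*(\mu_k+i\zeta)-X_*(\mu_k)\bigr]+\int\eh\,d\xi+o(1).
\]

(b) Apply Rouch\'e's theorem to $\Lambda Q=dQ^-(1+\fa)$. Above the line $y=y_L$,
the zeros of $\Lambda Q$ in the support of $\Psi$ lie in the discs. Each cluster
of discs meeting that support contains as many of them as it contains zeros of
$Q^-$. Off the circle $\Psi$ has gradient at most $L^C$ there, and $\Psi\ge0$.
Hence
\[
\sum_{\Im\mu_k>y_L}\Psi(\mu_k)\le
\sum_{\Im(\mu_k+i\zeta)>y_L}\Psi(\mu_k+i\zeta)+o(1).
\]

(c) Let $\mathcal N(x)$ count the zeros of $\Lambda Q$ with $|y|<y_L$ and real
part in $[-x_1,x)$. Let $\mathcal N_1(x)$ count likewise the zeros of $Q^-$ with
$0\le y<y_L$, real ones having weight $\frac12$. Call $x$ regular if
$\Lambda Q(x)\ne0$ and $x$ is at distance at least $y_L$ from the real parts of
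the centres of the discs.

For regular $x$, (\ref{jen}) and $\fa=\fa_0R^+/R^-$ give
$\partial_y\log|\fa|\le-cL+O^*(1/y_L)<0$ on the segment from $x$ to $x+iy_L$. So
$|\fa|<1$ on the upper half of the boundary of a rectangle
$[x,x']\times[-y_L,y_L]$ with $x,x'$ regular. Along this half, from $x'$ to $x$,
the argument of $dQ^-$ increases by $\pi[2\mathcal N_1+\xi]_x^{x'}$, and that of
$1+\fa$ increases by $-\pi[\{\xi\}]_x^{x'}$. Since $\Lambda Q$ is real on
$\mathbb R$, the argument principle shows that
$\mathcal N-2\mathcal N_1-\lfloor\xi\rfloor$ is constant on regular points.

The irregular points have measure $O^*(y_L)$. By monotonicity of $\mathcal N$
and $\mathcal N_1$, the deviation from the constant is $O^*(Ly_L)$ there.
Integrate against $-\eh'$ and use (\ref{saw}), which applies by Step~1. The error
is $O^*(Ly_L^2)=o(1)$. Dropping the non-negative contribution of the zeros of
$\Lambda$, and using the H\"older continuity of $X$ up to $\mathbb R$, we get
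\[
\int\eh\,d\xi\ge\sum_{|\Im\mu_k|<y_L}\eh(\Re\mu_k)
-2\sum_{0\le\Im(\mu_k+i\zeta)<y_L}\Psi(\mu_k+i\zeta)-o(1).
\]

We insert (c) in (a) and use twice the inequality (b). A root with
$|\Im\mu_k|<y_L$ then contributes
$\Re\varepsilon(\mu_k)+\eh(\Re\mu_k)=\ep(\Re\mu_k)+O(y_L^2)$. Any other root
contributes
\[
2h+X_*(\mu_k+i\zeta)-X_*(\mu_k)+2\Psi(\mu_k)-2\Psi(\mu_k+i\zeta).
\]
Use $X_*(\mu+i\zeta)=-X_*(\bar\mu)$ and the invariance of the set of roots under
conjugation. Writing $[t]=t-\max(t-h,0)+\max(-t-h,0)$ for the truncation of $t$
to $[-h,h]$, we obtain
\begin{equation}\label{key}
E-E_0\ge\sum_{|\Im\mu_k|<y_L}\ep(\Re\mu_k)
+2\sum_{|\Im\mu_k|\ge y_L}\bigl(h-[X_*(\mu_k)]\bigr)-o(1).
\end{equation}
Every term is non-negative. By Lemmas~\ref{real} and~\ref{X}, a root outside
$I_b$, or its conjugate, contributes at least $c>0$. Since $E-E_0\le\epsilon$,
all roots lie in $I_b$.

\emph{Step 3: identification.}
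Now $R$ has no zeros outside $I_b$, so (\ref{jen}) gives $R'/R=O(\log L)$ on
$\partial I_{4b}$. By the residue theorem, $\int p\,d\nu=O(\log L)$ and
$\xi-\xi_0=O(\log L)$ on $I_{2b}$. Hence $\Re\xi'>0$ on the convex set $I_b$, and
the zeros of $1+\fa$ in it are real and simple. So the $\mu_k$ are real and
distinct, and the $\xi(\mu_k)$ are distinct integers.

By (\ref{ph}) these integers differ from $1,\dots,N$ only within $C\epsilon L$ of
the two ends. In increasing order they equal $n_k+\ell$ for some integer $\ell$
and some pair of partitions $Y$. Counting unit moves as in Lemma~\ref{states}
gives $(2\pi v_F/L)|Y|\le(1+o(1))\epsilon$. The formula for $P=\int p\,d\nu$
then gives $\ell=O(\log L)$. The uniqueness statement of Lemma~\ref{states}
completes the proof.
\end{proof}

\section{Asymptotic form of the correlation function}\label{sec4}

\subsection{Form factors}

For a label $(\ell,Y)$ let $S_Y(\alpha)$ be a holomorphic square root of
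$\langle\lambda|\mu\rangle^2/\langle\lambda|\lambda\rangle\langle\mu|\mu\rangle$.
It exists on $|\alpha-\ell|\le1$ because (\ref{gaud}) does not vanish. For real
$\alpha$, $|S_Y|$ is the modulus of the overlap of the normalized states. Thus
$S_Y(\ell)=0$, except that $S_\emptyset(0)=\pm1$. Differentiating the identity
$\kappa^{\sn_1}=(\sA+\kappa\sD)(-u_0)\sT(-u_0)^{-1}$ between these states gives,
as in \cite{K2}, the form factor of $\sn_1$ for every excited label:
\begin{equation}\label{ff}
|\mathsf f_{\ell,Y}|=\pi^{-1}\bigl|\sin(P/2)\,S_Y'(\ell)\bigr| .
\end{equation}

Following \cite{Sl,K2}, we extract a Cauchy determinant. Put $R=Q/Q_0$,
$x_k=\xi_0(\mu_k)$, $\fc(u)=\coth u+1$, $K_\kappa=\fc^--\kappa\fc^+$ and
\[
\varphi(u,w)=\log\frac{L\sinh(u-w)}{\xi_0(u)-\xi_0(w)} .
\]

\begin{lemma}\label{fact}
If no $x_k$ is an integer, then $S_Y=\cG\cF e^{\cE}$ for a suitable choice of the
square root, where
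\begin{align*}
\cG&=\frac{\prod_{k<l}(x_l-x_k)(l-k)}{\prod_k\Gamma(x_k)\Gamma(N+1-x_k)},\\
\cF&=\det\bigl[\delta_{kl}-w_kK_\kappa(\mu_k-\mu_l)\bigr],\qquad
w_k=\frac{R^-(\mu_k)}{(1+\fa_0(\mu_k))R'(\mu_k)},\\
2\cE&=2\int u\,d\nu+\iint\bigl[\varphi(u,w)-\log\sinh(u-w-i\zeta)\bigr]d\nu\,d\nu\\
&\quad+\sum_k\log\frac{\xi_0'(\mu_k)}{\xi'(\mu_k)}
-\log\det\Theta_\lambda-\log\det\Theta_\mu .
\end{align*}
\end{lemma}

\begin{proof}
The entry in (\ref{slav}) equals $(1+\fa_0(\mu_k))\fc-\fc^--\fa_0(\mu_k)\fc^+$,
evaluated at $\mu_k-\lambda_j$. To the last two terms apply the partial fraction
expansion
\[
\fc(u-\lambda_j)=R(u)\sum_l\fc(u-\mu_l)\,\fc(\mu_l-\lambda_j)/R'(\mu_l),
\]
and use $\fa_0R^+=-\kappa R^-$ at $\mu_k$. The determinant becomes
\begin{equation}\label{split}
\cF\,\det[\fc(\mu_k-\lambda_j)]\prod_k(1+\fa_0(\mu_k)).
\end{equation}
Here $1+\fa_0(\mu_k)=-2ie^{i\pi x_k}\sin\pi x_k$. Cauchy's determinant formula
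gives
\[
\det{}^2[\fc(\mu_k-\lambda_j)]=\det{}^2\Bigl[\frac1{x_k-j}\Bigr]\,
e^{2\int u\,d\nu+\iint\varphi\,d\nu\,d\nu}\prod_k\xi_0'(\lambda_k)\xi_0'(\mu_k)
\]
and $\det[\sin(\pi x_k)/\pi(x_k-j)]=\pm\cG$. Multiplying the Bethe equations
gives $\prod(a/d)(\lambda_k)=1$ and $\prod(a/d)(\mu_k)=\kappa^N$. After division
by the two norms (\ref{gaud}), the remaining factors combine into
$\prod R^-(\lambda_k)/R^-(\mu_k)$. This is the $\log\sinh$ term of $\cE$.
\end{proof}

Let $\mathrm{ct}$ and $\mathrm{hk}$ denote the content and the hook length of a
box. Put $z=\alpha\cZ$ and
\[
s_Y(\alpha)=\prod_{\square\in Y^R}\frac{-z-\mathrm{ct}(\square)}{\mathrm{hk}(\square)}
\prod_{\square\in Y^L}\frac{z-\mathrm{ct}(\square)}{\mathrm{hk}(\square)} .
\]
Each product is, up to sign, a specialized Schur function. The Cauchy identity
\cite{Mac} gives the summation formula used in \cite{K3}:
\begin{equation}\label{cauchy}
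\sum_{|Y^R|=n,\ |Y^L|=n'}|s_Y|^2=\frac{(|z|^2)_n}{n!}\,\frac{(|z|^2)_{n'}}{n'!}.
\end{equation}

Let $r=r(Y)$ be the number of $n_k$ outside $[1,N]$, which is the sum of the two
Frobenius ranks. Let $M$ be the matrix of the products for the hooks $(i|j)$,
multiplied by $\beta^{(i+j+1)/2}$ with $0<\beta<1$. By the formulas of Giambelli
and Cauchy--Binet, the sum of the squared moduli over one partition, with weight
$\beta^{\mathrm{size}}t^{\mathrm{rank}}$, is $\det(1+tMM^*)$. For $t\ge1$ this is
at most $\det(1+MM^*)^t=(1-\beta)^{-t|z|^2}$. Taking $\beta=1-1/\epsilon L$ gives
\begin{equation}\label{rank}
\sum_{|Y|\le\epsilon L/v_F}|s_Y|^2\,t^{r(Y)}\le C(\epsilon L)^{2t|z|^2}.
\end{equation}

\begin{lemma}\label{asy}
Put $\hat\ell=1+|\ell|$. At $\alpha=\ell$, with $o(1)$ uniform in $\ell$,
\[
|S_\emptyset'|\le L^{-\ell^2\cZ^2+o(1)\hat\ell^2},\qquad
\sum_Y\bigl|(S_Y-s_YS_\emptyset)'\bigr|^2
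\le\epsilon^{2+2\ell^2\cZ^2}L^{o(1)\hat\ell^2}.
\]
\end{lemma}

\begin{proof}
We first take $\alpha$ on the two long sides of the rectangle
$|\Re\alpha-\ell|\le\log^{-3}L$, $|\Im\alpha|\le\eta=\log^{-5}L$. This keeps the
$x_k$ away from the integers. A subscript $Y$ or $\emptyset$ indicates the label.
By Lemma~\ref{states},
\begin{equation}\label{moves}
\sum_k|\mu_k-\lambda_k|=O(\hat\ell),\qquad
\sum_k|\mu_{k,Y}-\mu_{k,\emptyset}|=O^*(\epsilon).
\end{equation}

\emph{The factor $e^\cE$.}
The kernels in $\cE$ are holomorphic and bounded near $I$. The matrices
$\Theta-1$ have entries $O(1/L)$ and absolute row sums bounded away from $1$. So
(\ref{moves}) gives $\cE_\emptyset=O(\hat\ell^2)$ and
$\cE_Y-\cE_\emptyset=O^*(\epsilon)$.

\emph{The factor $\cF$.}
Let $b_L=\log^{-8}L$. On $I_{b_L}$ we have $|\Im F|\ge c\eta$. So the only poles
there of $\mathsf w=R^-/((1-e^{2\pi iF})R)$ are the $\mu_k$, with residues $w_k$.
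Hence
\[
\cF=\sum_n\frac{(-1)^n}{n!}\oint_{\partial I_{b_L}}\prod_{i=1}^n
\frac{\mathsf w(u_i)du_i}{2\pi i}\,\det_{n}K_\kappa(u_i-u_j).
\]
On this contour
\[
|\log R(u)|\le C\sum_k\frac{|\mu_k-\lambda_k|}{|u-\lambda_k|}
\le C\hat\ell\log\log L .
\]
So $|\mathsf w|\le B=e^{C\hat\ell\log\log L}$, and (\ref{moves}) gives
$\mathsf w_Y/\mathsf w_\emptyset=1+O^*(\epsilon)$. The kernel $K_\kappa$ is
holomorphic in a fixed neighbourhood. By polynomial approximation, the $j$-th
singular value of the $n\times n$ matrix is at most $Cne^{-cj}$. The $n$-th term
of the series is therefore at most $(CB)^ne^{-cn^2}$. It follows that
\[
|\cF_\emptyset|\le e^{C\log^2B}=L^{o(1)\hat\ell^2},\qquad
|\cF_Y-\cF_\emptyset|\le\epsilon L^{o(1)\hat\ell^2}.
\]

\emph{The factor $\cG$.}
Write $x_k=n_k+\gamma_k$ and $\phi(n)=\alpha Z(\xi_0^{-1}(n))$. We deform the
shifts $\gamma_k$ linearly, first from $F(\mu_k)$ to $\phi(n_k)$ and then to the
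constant $z$. Throughout, $\gamma_k=O(\hat\ell)$,
$\gamma_k-\gamma_l=O(\hat\ell|n_k-n_l|/L)$ and $|\Im\gamma_k|\ge c\eta$. With
$\psi=\Gamma'/\Gamma$,
\[
\partial_{x_k}\log\cG=\sum_{l\ne k}\frac1{x_k-x_l}-\psi(x_k)+\psi(N+1-x_k).
\]
This vanishes when $x_l=l$ for all $l$. Put $e(n)=1+\min(|n|,|N-n|)$. For
$1\le n_k\le N$ the derivative is $O^*(1/e(n_k)+\sum_j1/|n_k-j|)$, where $j$ runs
over the $2r$ added and removed integers. For the other $r$ values of $k$ it is
$O^*(1)$. The derivatives thus have total modulus $O^*(1+r)$. So the first
deformation changes $\log\cG$ by $O^*(\epsilon(1+r))$.

In the second deformation $x_k=x(n_k)$ with $x(n)=n+z+t(\phi(n)-z)$,
$0\le t\le1$. Since $Z$ is even, $\dot x(n)=O(\hat\ell\,e(n)/L)$. For
$Y=\emptyset$, the derivative of $\log\cG$ in $t$ is
\begin{multline*}
\sum_{k<l}(\dot x_k-\dot x_l)\Bigl(\frac1{x_k-x_l}-\frac1{k-l}\Bigr)\\
+\sum_k\dot x_k\bigl[\psi(k)-\psi(x_k)+\psi(N+1-x_k)-\psi(N+1-k)\bigr].
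\end{multline*}
Each term of the first sum is $O(\hat\ell^2/L^2)$. The bracket is
$O(\hat\ell/e(k))$ if $e(k)\ge C\hat\ell$, and $O^*(1)$ otherwise. The total is
$O(\hat\ell^2)$.

For the ratio $\cG_Y/\cG_\emptyset$, put
$J(n,n')=(\dot x(n)-\dot x(n'))/(x(n)-x(n'))$. Its gradient is $O^*(L^{-2})$. The
pair terms contribute $\sum_{k<l}(J(n_k,n_l)-J(k,l))=O^*(|Y|/L)$. The Gamma
functions contribute $2r$ terms, each $O^*(\epsilon)$. So this deformation also
changes $\log(\cG_Y/\cG_\emptyset)$ by $O^*(\epsilon(1+r))$.

For the constant shift, Stirling's formula gives
\begin{equation}\label{G0}
\cG_\emptyset=\prod_{k=1}^N\frac{\Gamma(k)^2}{\Gamma(k+z)\Gamma(k-z)},\qquad
|\cG_\emptyset|\le N^{-\Re z^2}e^{C\hat\ell^2\log2\hat\ell}.
\end{equation}
In $\cG_Y/\cG_\emptyset$ the Gamma functions give
$(-z-\mathrm{ct})/(N+\mathrm{ct}+z)$ for each box of $Y^R$, and
$(z-\mathrm{ct})/(N+\mathrm{ct}-z)$ for each box of $Y^L$. By the hook-content
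formula, the Vandermonde ratio gives $(N+\mathrm{ct})/\mathrm{hk}$ for each box,
times a factor $\exp O(|Y^R||Y^L|/N^2)$ coupling the two ends. Returning to the
true shifts, we have shown that
\[
\cG_Y=\cG_\emptyset\,s_Y\,e^{O^*(\epsilon(1+r))},\qquad
|\cG_\emptyset|\le L^{-\ell^2\cZ^2+o(1)\hat\ell^2}.
\]

\emph{Conclusion.}
With $t=1+1/\log L$ we have
$|e^{O^*(\epsilon(1+r))}-1|\le O^*(\epsilon)t^{r/2}$. Also
$|z|^2=\ell^2\cZ^2+O(1/\log L)$. The three estimates and (\ref{rank}) prove the
bounds of the lemma, without the derivatives, on the long sides.

On the whole rectangle, $|S_Y|$ and $|s_Y|$ are at most $e^{CL^2}$, by
(\ref{gaud}) and $\|\mathsf B(\mu_k)\|\le C^L$. Seen from
$|\alpha-\ell|\le\eta/2$, the short sides have harmonic measure at most
$e^{-c\log^2L}$. Apply the two-constants theorem to $S_\emptyset$ and to the
vector $(S_Y-s_YS_\emptyset)_Y$. The bounds then hold in that disc, and Cauchy's
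inequality gives them for the derivatives.
\end{proof}

Define
\begin{equation}\label{AL}
\cA_L=4\Bigl(\frac L{2\pi}\Bigr)^{2\cZ^2}
\bigl(|\mathsf f_{1,\emptyset}|^2+|\mathsf f_{-1,\emptyset}|^2\bigr).
\end{equation}
By Lemma~\ref{asy}, $\cA_L\le L^{o(1)}$.

\begin{lemma}\label{pos}
If $\Delta>0$, then $\cA_L\ge c>0$.
\end{lemma}

\begin{proof}
Take $Y=\emptyset$ and $\alpha=1$. By Lemmas~\ref{real} and~\ref{states} the
shifts $F(\mu_k)$ lie in a compact subset of $(0,1)$. The two deformations in the
last proof then remain valid, and the product (\ref{G0}) gives
$|\cG|\ge cL^{-\cZ^2}$. Also $\cE=O(1)$. It remains to show that
$|\partial_\alpha\cF|\ge c$.

The $\mu_k$ interlace with the $\lambda_k$, so $\chi_k=1/R'(\mu_k)>0$. Put
$\hat K_{kl}=K(\mu_k-\mu_l)$. Its entries lie between two positive constants, and
it is positive semidefinite because $K$ has a positive Fourier transform. We have
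$K_1=2\pi iK$ and $1/R(u)=\text{const}+\sum\chi_l\coth(u-\mu_l)$. Hence
\[
2\pi i(\hat K\chi)_k=\frac1{R^-(\mu_k)}-\frac1{R^+(\mu_k)}=\frac{\chi_k}{w_k}.
\]
So the numbers $\hat w_k=2\pi iw_k$ are positive. The matrix
$\mathsf M=\operatorname{diag}(\hat w)\hat K$ has Perron eigenvalue $1$, with
eigenvector $\chi$. In particular $\cF=0$ and $\sum\hat w_k\le C$.

The other eigenvalues of $\mathsf M$ are non-negative and have bounded sum. By
Hopf's inequality \cite{Ho} they are at most
$(\max\hat K_{kl}-\min\hat K_{kl})/(\max\hat K_{kl}+\min\hat K_{kl})$. The product
$\Pi'$ of the non-zero eigenvalues of $1-\mathsf M$ is therefore at least $c$.
Writing $\mathbf 1=(1,\dots,1)^T$, we get
\[
\mathbf 1^T\operatorname{adj}(1-\mathsf M)\,\hat w
=\Pi'\,\frac{(\sum\chi_k)^2}{\chi^T\hat K\chi}\ge c .
\]

The derivation of (\ref{split}) also works with $\coth u-1$ in place of $\fc$.
Call the resulting determinant $\tilde\cF$. Comparing the two forms gives
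$\tilde\cF=e^{2\varsigma}\cF$ for all $\alpha$ near $1$, where
$\varsigma=\sum(\mu_k-\lambda_k)$ is positive and bounded at $\alpha=1$. The two
kernels differ by the constant $2(1-\kappa)$. Differentiating this rank-one
perturbation at $\alpha=1$ gives
\[
(e^{2\varsigma}-1)\,\partial_\alpha\cF
=-2\,\mathbf 1^T\operatorname{adj}(1-\mathsf M)\,\hat w ,
\]
which proves the claim.
\end{proof}

\subsection{Summation}

\begin{proof}[Proof of the theorem]
Keep (\ref{window}). The connected correlation of $\sn_1$ and $\sn_{m+1}$ on the
ring is $C_L=\sum_n|\mathsf f_n|^2\cos P_nm$, summed over the excited states of
the sector. By Lemma~\ref{rate},
\[
\langle\sigma_1^z\sigma_{m+1}^z\rangle=(1-2D)^2+4C_L+O(m^{-12}).
\]

We remove the high energies with the filter of Hastings and Koma \cite{HK}. The
Lieb--Robinson bound \cite{LR} for $[\sn_{m+1}(t),\sn_1]$ gives
\[
\sum_n|\mathsf f_n|^2\cos(P_nm)\sin(\omega_nt)=O(|t|e^{-cm})\qquad(|t|\le cm).
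\]
Multiply by $(2/\pi t)\exp(-t^2/4m^{2-2\delta})$ and integrate over $t>0$. This
turns $\sin\omega t$ into $\operatorname{erf}(m^{1-\delta}\omega)$, so
\[
C_L=\sum_n|\mathsf f_n|^2\cos(P_nm)\erfc(m^{1-\delta}\omega_n)+O(e^{-cm^{2\delta}}).
\]
States with $\omega_n>\epsilon$ contribute $O(e^{-cm^{2\delta}})$. By
Lemmas~\ref{tame} and~\ref{complete}, we may restrict the sum to the labels
$(\ell,Y)$, with a further error $O(1/L)$.

Put $f(k)=\erfc(v_Fm^{1-\delta}k)$. By (\ref{Pw}), the filter equals
$f(2\pi|Y|/L)+O(\epsilon m^\delta)$. In the explicit sums below, the restriction
on $|Y|$ can be dropped because $f$ decays rapidly.

\emph{Labels with $|\ell|\ge2$.}
Here $S_\emptyset(\ell)=0$. Lemma~\ref{asy} and (\ref{rank}) bound the total
weight at fixed $\ell$ by $\epsilon^{2\ell^2\cZ^2}L^{o(1)\ell^2}$. The sum over
$\ell$ is at most $\epsilon^{8\cZ^2}L^{o(1)}$, and $8\cZ^2>2\cZ^2+1$ because
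$\cZ>\frac12$.

\emph{Labels with $\ell=0$.}
Here $P=O(\epsilon)$ and $S_\emptyset(0)=\pm1$, while $s_Y(0)=0$ for
$Y\ne\emptyset$. By Lemma~\ref{asy} we may replace $S_Y'(0)$ by $\pm s_Y'(0)$ in
(\ref{ff}). The resulting error in the sum is $\epsilon^3L^{o(1)}$. By
(\ref{cauchy}), $s_Y'(0)=0$ unless one partition is empty, and the squares sum to
$\cZ^2/n$ when the other has size $n$. Replacing the sum over $k=2\pi n/L$ by an
integral, we obtain
\[
\frac{\cZ^2}{2\pi^2}\,\mathcal I_0+O(\epsilon^3m^\delta L^{o(1)}),\qquad
\mathcal I_0=\int_0^\infty k\cos(mk)f(k)\,dk .
\]

\emph{Labels with $\ell=\pm1$.}
By Lemma~\ref{asy} and (\ref{rank}), we may replace $|\mathsf f_{\ell,Y}|^2$ by
$|\mathsf f_{\ell,\emptyset}|^2|s_Y(\ell)|^2$. The total error is
$\epsilon^{2\cZ^2+1}L^{o(1)}$. We then use (\ref{cauchy}) and, for $k\le1$,
\[
\Bigl(\frac{2\pi}L\Bigr)^{\cZ^2}\sum_{n\le Lk/2\pi}\frac{(\cZ^2)_n}{n!}
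=\frac{k^{\cZ^2}}{\Gamma(\cZ^2+1)}+O(L^{-1/4}).
\]
Summation by parts in both variables replaces the double sum by an integral, with
error $O(m^2L^{-1/4})=O(m^{-4})$. The contribution is
$\frac14\cA_L\cos(2\pi Dm)\,\mathcal I_1+O(\epsilon^{\theta+1}m^\delta L^{o(1)})$,
where
\[
\mathcal I_1=\int_0^\infty\!\!\int_0^\infty
\frac{(kk')^{\cZ^2-1}}{\Gamma(\cZ^2)^2}\,e^{im(k-k')}f(k+k')\,dk\,dk' .
\]

\emph{The two integrals.}
If $f(k)$ is replaced by $e^{-wk}$, they equal $(w^2-m^2)/(w^2+m^2)^2$ and
$(w^2+m^2)^{-\cZ^2}$. Rescale $k$ by $1/m$. Each integral then pairs a fixed
tempered measure on $[0,\infty)$ with $f_0(m^{-\delta}k)$, where $f_0$ is a
Schwartz function equal to $\erfc(v_Fk)$ for $k>-1$. The formulas just given show
that the Fourier transform of the measure is smooth and even on $(-1,1)$.
Taylor's formula therefore gives an asymptotic series in
$m^{-2j\delta}f_0^{(2j)}(0)$. These derivatives vanish for $j\ge1$. Hence
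$\mathcal I_0=-m^{-2}$ and $\mathcal I_1=m^{-2\cZ^2}$, up to errors smaller than
every power of $m$.

Collecting the terms, for every even $L$ in the range (\ref{window}) we have
\begin{equation}\label{pre}
\langle\sigma_1^z\sigma_{m+1}^z\rangle=(1-2D)^2-\frac{2\cZ^2}{\pi^2m^2}
+\cA_L\frac{\cos2\pi Dm}{m^{2\cZ^2}}+O(m^{-\theta-1+8\delta}).
\end{equation}
If $\cZ^2\ge\frac32$, the oscillating term is absorbed in the remainder, and
(\ref{main}) follows.

Otherwise take $\delta$ so small that $\beta=\theta+1-2\cZ^2-8\delta>0$. The left
side of (\ref{pre}) does not depend on $L$. So, when
$|\cos2\pi Dm|\ge\frac12$, the number $\cA_L$ varies by $O(m^{-\beta})$ over the
range (\ref{window}). This condition holds for at least one of $m$ and $2m$. We
may thus choose $m_0\in\{m,2m\}$ and $m_{j+1}\in\{m_j^2,2m_j^2\}$ satisfying it.
Consecutive ranges overlap, so $\cA_L$ converges to a limit $\cA$, and
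$\cA_L-\cA=O(m^{-\beta})$ in (\ref{pre}). Since $\delta$ is arbitrarily small,
this proves (\ref{main}). The remaining assertions are Lemmas~\ref{real}
and~\ref{pos}.
\end{proof}

\section{Concluding remarks}\label{sec5}

The theorem establishes the power law proposed in \cite{FW}, with its exact
exponent. It also proves the two-term formula of \cite{K1} without a convergence
hypothesis, and with a power bound on the remainder. For $\Delta>0$ the
oscillating term always leads, because its amplitude cannot vanish at any field
in the range. For $\Delta<0$ the leading term is $-2\cZ^2/\pi^2m^2$.

Complex Bethe roots are excluded by the inequality (\ref{key}), which does not
require them to form strings. Lemma~\ref{complete} classifies only the tame
eigenvalues. The others are shown to have negligible weight in $\sn_1\Omega$, not
to be absent.

The estimates are not uniform as $h\to0$, where $q\to\infty$ and the energy cost
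in (\ref{key}) disappears. We therefore make no claim at zero field. When
$\cZ^2\ge\frac32$, our remainder is too large to resolve the oscillating term.
The transverse and time-dependent correlation functions are not treated here.

\begin{thebibliography}{99}
\bibitem{DGK} M. Dugave, F. G\"ohmann and K. K. Kozlowski:
\textit{SIGMA} \textbf{10} (2014) 043.
\bibitem{YY} C. N. Yang and C. P. Yang:
\textit{Phys. Rev.} \textbf{150} (1966) 321--327 and 327--339.
\bibitem{Koz} K. K. Kozlowski:
\textit{Commun. Math. Phys.} \textbf{357} (2018) 1009; arXiv:1508.05741.
\bibitem{LP} A. Luther and I. Peschel:
\textit{Phys. Rev.} B \textbf{12} (1975) 3908.
\bibitem{Hal} F. D. M. Haldane:
\textit{Phys. Rev. Lett.} \textbf{45} (1980) 1358.
\bibitem{FW} Y. Fujii and M. Wadati:
``Asymptotic form of two-point correlation function of the $XXZ$ spin chain'',
arXiv preprint (February 2000).
\bibitem{K1} N. Kitanine, K. K. Kozlowski, J. M. Maillet, N. A. Slavnov and
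V. Terras: \textit{J. Stat. Mech.} (2009) P04003.
\bibitem{K2} N. Kitanine, K. K. Kozlowski, J. M. Maillet, N. A. Slavnov and
V. Terras: \textit{J. Math. Phys.} \textbf{50} (2009) 095209; arXiv:0903.2916.
\bibitem{K3} N. Kitanine, K. K. Kozlowski, J. M. Maillet, N. A. Slavnov and
V. Terras: \textit{J. Stat. Mech.} (2011) P12010.
\bibitem{Koz2} K. K. Kozlowski:
``Long-distance and large-time asymptotic behaviour of dynamic correlation
functions in the massless regime of the XXZ spin-1/2 chain'', arXiv:1903.00207.
\bibitem{BM} G. Benfatto and V. Mastropietro:
\textit{Rev. Math. Phys.} \textbf{13} (2001) 1323.
\bibitem{DKLM} H. Duminil-Copin, K. K. Kozlowski, P. Lammers and I. Manolescu:
``Gaussian free field convergence of the six-vertex model with
$-1\le\Delta\le-\frac12$'', arXiv:2603.06268.
\bibitem{OAI} OpenAI:
``The Gaussian free field limit of the balanced six-vertex model with variance
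multiplier $1/\arcsin(c/2)$'', preprint, github.com/openai/math (2026).
\bibitem{Ry} K. Ryan:
``The spin-1/2 Heisenberg XXZ chain and the Lorentz mirror model with loop
weight 2'', arXiv:2608.21306.
\bibitem{FGK} S. Faulmann, F. G\"ohmann and K. K. Kozlowski:
``Dressed energy of the XXZ chain in the complex plane'', arXiv:2106.06732.
\bibitem{Sl} N. A. Slavnov:
\textit{Theor. Math. Phys.} \textbf{79} (1989) 502 and \textbf{82} (1990) 273.
\bibitem{KMT} N. Kitanine, J. M. Maillet and V. Terras:
\textit{Nucl. Phys.} B \textbf{567} (2000) 554.
\bibitem{KBI} V. E. Korepin, N. M. Bogoliubov and A. G. Izergin:
\textit{Quantum Inverse Scattering Method and Correlation Functions}
(Cambridge University Press, 1993).
\bibitem{CGTV} C.-F. Chen, J. Garza-Vargas, J. A. Tropp and R. van Handel:
``A new approach to strong convergence'', arXiv:2405.16026.
\bibitem{TV} V. Tarasov and A. Varchenko:
``Bases of Bethe vectors and difference equations with regular singular
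points'', arXiv:q-alg/9504011, section 4.
\bibitem{Mac} I. G. Macdonald:
\textit{Symmetric Functions and Hall Polynomials}, 2nd ed.
(Oxford University Press, 1995), chapter I.
\bibitem{Ho} E. Hopf: \textit{J. Math. Mech.} \textbf{12} (1963) 683.
\bibitem{HK} M. B. Hastings and T. Koma:
\textit{Commun. Math. Phys.} \textbf{265} (2006) 781.
\bibitem{LR} E. H. Lieb and D. W. Robinson:
\textit{Commun. Math. Phys.} \textbf{28} (1972) 251.
\end{thebibliography}
\end{document}
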